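\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}
\newtheorem{note}[theorem]{\sc Note}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Ch}{\mathsf{Ch}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\md}[1]{\langle #1\rangle}
\renewcommand{\labelenumi}{{\rm(\alph{enumi})}}

\begin{document}

\title[Homotopy groups and polynomial hyperplanes]{Homotopy groups of complements and monodromy of polynomial hyperplanes}
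\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let us call a polynomial $f:\bC^{n+1}\to\bC$ a {\em polynomial hyperplane} if $\bC[x_0,\dots,x_n]/(f)$ is a polynomial ring in $n$ variables. Its zero set $V$ is a copy of $\bR^{2n}$ in $\bR^{2n+2}$, in other words a knot. For $n=1$ such an $f$ is a coordinate (cf.\ \cite{AM}, \cite{Su}), and the Abhyankar--Sathaye conjecture predicted the same for all $n$. Sathaye \cite{Sa} also raised the weaker question whether the other fibres of $f$ are affine spaces. This paper answers two questions on how far the topology can be from these predictions:
\smallskip
\par (1) {\it which rational homology and monodromy can the general fibre $F$ of a polynomial hyperplane have, up to a shift of degrees?}
\par (2) {\it which modules occur as the first non-trivial higher homotopy group of $\bC^{n+1}\setminus V$?}
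\smallskip

The invariant in (2), a module over $\Lambda=\bZ[t,t^{-1}]$, was introduced for affine hypersurfaces by Libgober \cite{Li}. Libgober and Tib\u ar \cite[Theorem 4.2]{LT} identified it with the first non-trivial homology group of $F$ when $0$ is the only atypical value. Dimca and N\'emethi \cite{DN} related Alexander modules to monodromy for general polynomials. For smooth knots, the corresponding realization problem goes back to Kervaire \cite{Ke} and Levine \cite{Le}.

The Abhyankar--Sathaye conjecture was recently disproved for $n\ge3$. The example of \cite{O1} is detected by a critical point on another fibre, and in that of \cite{O2} all fibres are affine spaces. These examples leave open whether $F$ can have any reduced homology. Smooth {\em contractible} hypersurfaces with non-contractible general fibre are classical (cf.\ \cite{Ka}). One of them is the Russell cubic, obtained by adding the cube of a new variable to the polynomial $x+x^2y+z^2$ of \cite[Example 3.3]{LT}. The difficulty lies in making $V$ an affine space: whether the Russell cubic becomes one after adding variables is listed as open in \cite{ADWW}.

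We find that the classical restrictions, from knot theory and from the monodromy theorem, are the only ones. In case (1), {\em a graded $\bQ[t,t^{-1}]$-module is a shift of the reduced rational homology of such an $F$ if and only if it is finite dimensional and each eigenvalue of $t$ is a root of unity whose order has at least two distinct prime factors} (cf.\ Theorem \ref{t:fibre}). In particular the Jordan blocks are arbitrary.

In case (2) the answer holds over the integers, torsion included: {\em a non-zero $\Lambda$-module occurs if and only if it is finitely generated over $\bZ$, the eigenvalues of $t$ are roots of unity, and $t-1$ is invertible on it} (cf.\ Theorem \ref{t:main}). For instance, the Alexander module of every algebraic knot occurs.

The proofs rest on a way of recognizing affine space. We attach to a morphism of smooth affine varieties a ``cone'', which is again a smooth affine variety, and show that cones obey the rules of distinguished triangles up to suspension and stable isomorphism. Several ingredients are known: affine modifications \cite{KZ}, Asanuma's use of the stable equivalence of embeddings \cite{As}, the deformation to the normal cone as a model of suspension \cite{ADO}, Jouanolou's device and Danielewski's fibre product trick. The analogy between modifications and handles is discussed in \cite[Remark 1]{ADWW}.

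The paper is arranged as follows. In section \ref{s:simple} we develop the calculus of cones and define a class of morphisms which we call simple. In section \ref{s:covers} we prove the necessary conditions and turn every simple morphism over $\bC^*$ into a polynomial hyperplane. In the last section we construct enough simple morphisms to settle (1) and then (2).

\section{A class of morphisms of smooth affine varieties}\label{s:simple}

By a {\em variety} we mean a smooth affine complex variety of pure dimension, possibly disconnected or empty, whose tangent bundle is stably trivial. We write $X\sim X'$ if $X\times\bC^m\cong X'\times\bC^{m'}$ for some $m,m'$. An {\em affine bundle} is a torsor under a vector bundle. If $P\to X$ is an affine bundle and $P,X$ are varieties, then it is a stably trivial vector bundle, so $P\sim X$ over $X$.

A morphism $g:B\to\bC^c$ {\em defines} $Y\subset B$ if $0$ is a regular value and $Y=g^{-1}(0)$. If $Y\subset B$ is any closed embedding of varieties, then $Y\times0$ is defined by a morphism in some $B\times\bC^m$. Indeed, after adding variables the conormal bundle is free. Lift a basis to a map $g$. By Nakayama's lemma $Y$ is open and closed in the scheme $g^{-1}(0)$. Take a function $e$ equal to $0$ on $Y$ and to $1$ on the rest of this scheme, and add a variable $v$ and the equation $(1-e)v+e$.

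Hence every morphism $\phi:X\to Y$ has a {\em presentation}: a closed embedding $X\subset Y\times\bC^m$ over $Y$, together with a map $p:Y\times\bC^m\to\bC^r$ defining it.

\begin{definition}
Let $g:B\to\bC^c$, $c\ge1$, define $Y$. Extend a presentation $p$ of $X\to Y$ to $B\times\bC^m$. The {\em modification} of $B$ by $X\to Y$ is
\[ B\md{X/Y}=\{(b,z,\Xi)\in B\times\bC^m\times\mathrm{Mat}_{r\times c}\mid p(b,z)=\Xi\,g(b)\}. \]
The {\em suspension} of $X$ is $SX=\bC\md{X/0}=\{(u,z,\xi)\mid p(z)=u\xi\}$.
\end{definition}

The equations have maximal rank: use $\Xi$ where $g\ne0$, and the directions tangent to $Y\times\bC^m$ where $g=0$. So $B\md{X/Y}$ is a variety. It is an affine bundle over $B\setminus Y$, and $g$ defines in it the subvariety $X\times\bC^{rc}$. Replacing $X$ by $X\times\bC$ multiplies it by $\bC$.

\begin{proposition}\label{p:mod}
Up to $\sim$ over $B$, the modification does not depend on $g$ or on the presentation. Moreover:
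\begin{enumerate}
\item if $B$ is defined by a morphism in $B'$, then $B'\md{B\md{X/Y}/B}\sim B'\md{X/Y}$;
\item for $X\to Y\to Z\subset B$, the variety $B\md{X/Z}$ is the modification of $B\md{Y/Z}$ by $X\times\bC^e\to Y\times\bC^e$, where $Y\times\bC^e$ is the preimage of $Z$;
\item for any $X\to\bC^N$ we have $(\bC^N\times\bC)\md{X/\bC^N\times0}\sim SX$.
\end{enumerate}
\end{proposition}

\begin{proof}
Adding variables $z'$ and equations $z'-\theta(b,z)$ to a presentation multiplies the modification by an affine space. So it suffices to compare the modifications $P,P'$ given by data $(g,p)$, $(g',p')$ with the same embedding $X\subset B\times\bC^m$. There are matrices of functions with $g=Gg'$ and $p'=Ap+Lg'$. Differentiating shows that $G$ and $A$ are invertible at the points of $X$.

Let $T$ be the space of $r'$-tuples $\Theta=(\Theta_i)$ of skew-symmetric $c'\times c'$ matrices, and let $\Theta(g')$ be the matrix with rows $(g')^{\mathsf T}\Theta_i$. Then
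\[ \Xi'=A\,\Xi\,G+L+\Theta(g') \]
defines a morphism $P\times T\to P'$ over $B\times\bC^m$. Over each point $(b,z)$ it is affine-linear. It is also onto: where $g'\neq0$, the matrix $\Theta(g')$ runs through all matrices which kill $g'$, and over $X$ the matrices $A,G$ are invertible. In both cases the fibres have dimension $\dim P+\dim T-\dim P'$. Thus $P\times T$ is given over $P'$ by an everywhere solvable linear system of constant rank. It is therefore an affine bundle over $P'$, and $P\sim P'$.

In (a), both sides are given by $p=\Xi g+\Xi'g'$, where now $g'$ defines $B$. In (b), both are given by $p=\Xi g$, $p'=\Xi'g$, where $p$ presents $Y\to Z$ and $p'$ presents $X\to Y$. In (c), use a presentation of the form $(p(z),\,x-\theta(z))$ and eliminate $x\in\bC^N$.
\end{proof}

We write $X\approx X'$ if $S^kX\sim S^{k'}X'$ for some $k,k'$. The {\em cone} of $\phi:X\to Y$ is
\[ C(\phi)=\bC^N\md{X/Y}, \]
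for an embedding $Y\subset\bC^N$ defined by a morphism. By \ref{p:mod}(a),(c), passing from $\bC^N$ to $\bC^{N+1}$ suspends the cone. Two embeddings of $Y$, in $\bC^N$ and in $\bC^{N'}$, differ by an automorphism of $\bC^{N+N'}$, since both are equivalent to the diagonal one. So $C(\phi)$ is well defined up to $\approx$. Clearly $C(\phi\times\id_\bC)\approx C(\phi)$, and the cone of an affine bundle is $\approx\pt$. We call {\em triangle} any triple which is termwise $\approx$ to some $(X,Y,C(\phi))$.

\begin{proposition}\label{p:cone}
Let $\phi:X\to Y$ and $\psi:Y\to Z$ be morphisms.
\begin{enumerate}
\item The cone of $B\md{X/Y}\to B$ is $\approx C(\phi)$. There is a morphism $S\phi:SX\to SY$, preserving $u$, with $C(S\phi)\approx C(\phi)$.
\item $(C(\psi\phi),C(\psi),C(\phi))$ is a triangle.
\item If $Y\approx\pt$, then $C(\phi)\approx X$.
\item If $\psi$ is an affine bundle, then $C(\psi\phi)\approx C(\phi)$.
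\end{enumerate}
\end{proposition}

\begin{proof}
The first claim is \ref{p:mod}(a). By \ref{p:mod}(b), $SX$ is a modification of $SY$ and $C(\psi\phi)$ is a modification of $C(\psi)$, in both cases by $\phi\times\id_{\bC^e}$. This gives the rest of (a), and (b). In (c) we may replace $\phi$ by $S^k\phi\times\id_{\bC^m}$, and so assume $Y=\bC^N$; then apply \ref{p:mod}(c). Finally (d) follows from (b) and (c).
\end{proof}

\begin{proposition}\label{p:omega}
Let $y\in SX$ be a point with $u(y)\neq0$, and put $\Omega X=C(y\to SX)$. Up to $\approx$, this depends only on the $\approx$-class of $X$.
\end{proposition}

\begin{proof}
On $SX=\{p(z)=u\xi\}$ the group $\bC^*$ acts by scaling $u$ and $\xi$, and $\eta\in\bC^m$ acts by
\begin{equation}\label{eq:act}
z\mapsto z+u\eta,\qquad \xi\mapsto\xi+\big(p(z+u\eta)-p(z)\big)/u .
\end{equation}
Together these actions are transitive on $\{u\ne0\}$, so the choice of $y$ is immaterial. If $X\sim X'$, then $SX\sim SX'$ over $\bC$, and $\Omega X\approx\Omega X'$ by \ref{p:cone}(d). It remains to prove $\Omega SX\approx\Omega X$.

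We use the following observation. If a vector group $G$ acts on $Y$, then for any $\phi:X'\to Y$ the map $G\times X'\to Y$, $(\gamma,x)\mapsto\gamma\phi(x)$, has cone $\approx C(\phi)$. Indeed, it is $\id_G\times\phi$ followed by the action map, which is a trivial affine bundle.

Write $Y=SX=\{q(w)=0\}$, with $w=(u,z,\xi)$ and $q=p(z)-u\xi$, and $SY=\{q(w)=u'\xi'\}$. By \ref{p:cone}(a), $\Omega X$ is $\approx$ to the cone of $S(y)\to SY$. The ring of $S(y)$ is obtained by adjoining the equations of the point $y$ divided by $u'$. Hence, up to a factor $\bC^e$, the variety $S(y)$ is the affine space with coordinates $u'$ and $\eta=(w-y)/u'$. Its map to $SY$ is $(\eta,u')\mapsto\eta\cdot\ell(u')$, where $\ell(u')$ is the point $w=y$, $\xi'=0$ over $u'$, and the action is \eqref{eq:act} for $SY$. By the observation, $\Omega X\approx C(\ell)$.

Now $SY=\{p(z)=u\xi+u'\xi'\}$ also carries the action $u'\mapsto u'+\lambda u$, $\xi\mapsto\xi-\lambda\xi'$ of $\lambda\in\bC$. Since $u(y)\neq0$, the line $\ell$ is the orbit of $\ell(1)$. By the observation again, $C(\ell)\approx C(\ell(1)\to SY)=\Omega Y$.
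\end{proof}

\begin{definition}
A variety $X$ is {\em negligible} if $\Omega^jX\approx\pt$ for some $j\ge0$. A morphism is {\em simple} if its cone is negligible.
\end{definition}

Since $\Omega(\pt)\approx\pt$, the condition then holds for all larger $j$. Affine bundles are simple, and $X$ is negligible if and only if $X\to\pt$ is simple.

\begin{theorem}\label{t:simple}
\begin{enumerate}
\item If two terms of a triangle are negligible, so is the third. In particular every morphism between negligible varieties is simple.
\item If two of $\phi,\psi,\psi\phi$ are simple, so is the third.
\item $B\md{X/Y}\to B$ is simple if and only if $X\to Y$ is.
\item A product of simple morphisms is simple.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\phi:X\to Y$ have cone $Z$. Applying \ref{p:cone}(b) to $x\to SX\to SY$, with $u(x)\neq0$, we obtain a triangle $(\Omega Y,Z,\Omega X)$. Repeating this gives the triangles $(\Omega Z,\Omega X,\Omega^2Y)$, $(\Omega^2X,\Omega^2Y,\Omega^2Z)$, and so on. If one of $X,Y,Z$ is negligible, then one of these triangles has middle term $\approx\pt$, coming from that variety. Its outer terms are $\Omega$-iterates of the other two varieties, and they are $\approx$ by \ref{p:cone}(c). This proves (a). Parts (b) and (c) follow from \ref{p:cone}(b) and \ref{p:cone}(a).

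For (d), fix a variety $T$ and let $\mathcal N$ be the class of those $X$ for which $X\times T\to T$ is simple. As $C(\phi)\times T$ is the modification of $\bC^N\times T$ by $\phi\times\id_T$, we have $C(\phi)\in\mathcal N$ if and only if $\phi\times\id_T$ is simple. Taking for $\phi$ the maps $X\to\pt$ and $y\to SX$, we see that $X$, $SX$ and $\Omega X$ belong to $\mathcal N$ simultaneously. Since $\mathcal N$ is stable under $\sim$ and contains the point, it contains all negligible varieties. So $\phi\times\id_T$ is simple when $\phi$ is, and (d) follows from (b).
\end{proof}

We shall use \ref{t:simple}(b) without further mention. The next result allows one to check simplicity stratum by stratum.

\begin{proposition}\label{p:glue}
Let $\psi:B'\to B$ be a morphism. Assume that $g:B\to\bC^c$ defines $Y$ and that $g\psi$ defines $Y'$. Let $H=\{(b,w)\in B\times\bC^c\mid w\cdot g(b)=1\}$, and define $H'$ likewise. If two of the morphisms $B'\to B$, $Y'\to Y$, $H'\to H$ are simple, so is the third.
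\end{proposition}

\begin{proof}
Let $p(b,z)$, $z\in\bC^m$, present $\psi$. It also presents $Y'\to Y$ and $H'\to H$. Consider
\[ P=\{p=u\xi\}=(B\times\bC)\md{B'/B\times0}. \]
The map $g$ defines in $P$ the subvariety $P_0=(Y\times\bC)\md{Y'/Y\times0}$, and $1-u$ defines in $P_0$ the subvariety $P_1\cong Y\times\bC^m$. We have
\[ P':=P\md{P_1/P_0}=\{p=u\xi,\ 1-u=w\cdot g\}=\{p=(1-w\cdot g)\xi\}=(B\times\bC^c)\md{H'/H}. \]
By \ref{t:simple}(c), $P\to B$ is simple if and only if $\psi$ is, and $P'\to B$ is simple if and only if $H'\to H$ is. Also $P'\to P$ is simple if and only if $P_1\to P_0$ is. As $P_1\to Y$ is simple, this holds if and only if $P_0\to Y$ is simple, that is, if and only if $Y'\to Y$ is. Now consider the composition $P'\to P\to B$.
\end{proof}

Note that $H=B\setminus Y$ when $c=1$.

\begin{corollary}\label{c:union}
If $\phi_i:X_i\to Y_i$, $i=1,2$, are simple, $\dim X_1=\dim X_2$ and $\dim Y_1=\dim Y_2$, then $\phi_1\sqcup\phi_2$ is simple.
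\end{corollary}

\begin{proof}
Form the cones $C_i\to\bC^N$ with the same $N$ and of the same dimension. By \ref{t:simple}(c), applied twice, we must show that
\[ P=(\bC^N\times\bC)\md{C_1\sqcup C_2/\bC^N\times\{0,1\}}=\{p=u(u-1)\xi\} \]
is negligible. The variety $P_1=\{p=u\xi\}\sim SC_1$ is negligible. The map $P\to P_1$, $\xi\mapsto(u-1)\xi$, is an isomorphism over $u\neq1$. Over $u=1$ it goes from $C_2\times\bC^r$ to an affine space. So it is simple by \ref{p:glue}.
\end{proof}

\begin{remark}\label{r:open}
An open subset $O=B\setminus\{e_1=\dots=e_s=0\}$ of a variety carries an affine bundle $J\to O$ whose total space is a variety, for instance $J=\{\sum w_ie_i=1\}$. A morphism $O'\to O$ of such sets lifts to $J'\to J$, because $J'$ is affine. We call it simple if the lift is. This does not depend on the choices, since two lifts are dominated by $J_1'\times_{O'}J_2'\to J_1\times_OJ_2$. Property \ref{t:simple}(b) persists, and in \ref{p:glue} we may replace $H'\to H$ by $B'\setminus Y'\to B\setminus Y$. For $c=1$, Proposition \ref{p:glue} also holds when $B,B'$ are such open sets, as one sees by applying it to $J'\to J$.
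\end{remark}

Everything non-trivial in section \ref{s:main} will come from torus knots, through the following fact.

\begin{proposition}\label{p:cusp}
Let $a,d\geq1$ be coprime and $U_d=\{(x,\sigma)\in\bC^2\mid x^a\neq\sigma^d\}$. Then $x^a-\sigma^d:U_d\to\bC^*$ is simple.
\end{proposition}

\begin{proof}
In $\bC^3$, with coordinates $x,\sigma,z$, let $O_\varepsilon$ be the complement of the curve $\Gamma_\varepsilon=\{(s^d,s^a,\varepsilon s)\mid s\in\bC\}$. By \ref{p:glue} with $g=z$, it suffices to prove that
\[ \gamma=(x^a-\sigma^d,z):O_0\to\bC^2\setminus0 \]
is simple. Let $O\subset\bC^4$ be the union of the $O_\varepsilon\times\{\varepsilon\}$. Choose $i\geq0$ and $j$ with $di+aj=1$. The family $O\to\bC$ is trivial on $\{\sigma=0\}$. It is also trivial on $\{\sigma\neq0\}$, by the change of coordinate $z\mapsto z-\varepsilon x^i\sigma^j$. So all the inclusions $O_\varepsilon\to O$ are simple, by \ref{p:glue} with $g=\sigma$.

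Let $e(x)$ be a polynomial equal to $0$ at $1$ and to $1$ at the other $a$-th roots of unity, and put
\[ \mu_\varepsilon(x,v)=\big(x,\ 1,\ \varepsilon x^i+(1-e(x))v+e(x)\big). \]
The preimage of $\Gamma_\varepsilon$ is the single point $o=(1,0)$. So we obtain $\mu:(\bC^2\setminus o)\times\bC\to O$. The curve $\Gamma_1\cong\bC$ is defined by $(x-z^d,\sigma-z^a)$, and $\mu_1$ is transversal to it. By \ref{p:glue}, $\mu_1:\bC^2\setminus o\to O_1$ is simple. Hence $\mu$ is simple, and so is $\mu_0:\bC^2\setminus o\to O_0$. Finally $\gamma\mu_0=(x^a-1,(1-e)v+e)$ extends to $\bC^2$, with a non-degenerate zero at $o$. It is simple by \ref{p:glue}, and therefore $\gamma$ is simple.
\end{proof}

\section{Infinite cyclic covers}\label{s:covers}

For a variety $X$ with a function $f$, put $X^*=\{f\neq0\}$ and
\[ \widetilde X=\{(x,\tau)\in X\times\bC\mid f(x)=e^{2\pi i\tau}\}. \]
This is an infinite cyclic cover of $X^*$, with deck transformation $t$. If $X^*=X$ we say that $X$ is {\em over $\bC^*$}. Morphisms between varieties with functions are required to preserve the functions.

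\begin{definition}
A $\Lambda$-module $M$ is {\em admissible} if it is finitely generated over $\bZ$, the eigenvalues of $t$ on $M\otimes\bC$ are roots of unity, and $t-1$ is bijective on $M$.
\end{definition}

We call an integer {\em mixed} if it has at least two distinct prime factors. The cyclotomic polynomial $\Phi_m$ has $\Phi_m(1)=\pm1$ exactly when $m$ is mixed. Hence the eigenvalues on an admissible module have mixed orders.

The next statement says that, as far as homology can see, a polynomial hyperplane has $0$ as its only atypical value. The argument is a standard one (cf.\ \cite{Mi}, \cite{DN}).

\begin{proposition}\label{p:nec}
Let $f$ be a polynomial hyperplane, $F$ its general fibre and $U=\bC^{n+1}\setminus V$. Then $H_i(F)\cong H_i(\widetilde U)$ for all $i$, with $t$ acting as the monodromy around $0$. For $i>0$ these modules are admissible.
\end{proposition}

\begin{proof}
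By the Gysin sequence, $U$ has the homology of a circle. By the Milnor sequence of the connected cover $\widetilde U\to U$, the map $t-1$ is bijective on $H_i(\widetilde U;K)$ for $i>0$ and all coefficients $K$. If $K$ is a field, these finitely generated $K[t,t^{-1}]$-modules are therefore finite dimensional.

Let $D_j$ be small closed discs around the non-zero atypical values, and let $F_j$ be a fibre over a point of $\partial D_j$. The map $\tau:\widetilde U\to\bC$ is a locally trivial fibration away from the logarithms of these values. By excision,
\[ H_*(\widetilde U,F;K)=\bigoplus\nolimits_j H_*(f^{-1}(D_j),F_j;K)\otimes_\bZ\Lambda . \]
For a field $K$ the left side is finite dimensional, so all the summands vanish. The groups $H_*(f^{-1}(D_j),F_j;\bZ)$ are finitely generated, so they vanish too. Thus $H_*(F)\cong H_*(\widetilde U)$. Taking $F$ close to $V$ identifies $t$ with the monodromy around $0$, whose eigenvalues are roots of unity by the monodromy theorem.
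\end{proof}

It is convenient to discard the eigenvalue $1$. Put $\Lambda'=\Lambda[(t-1)^{-1}]$, let $\Ch(X)$ be the singular complex of $\widetilde X$ tensored with $\Lambda'$, and let $h_*(X)$ be its homology. For a morphism $\phi$, let $\Ch(\phi)$ be the mapping cone of the induced chain map, with homology $h_*(\phi)$. We have $h_*(T\times\bC^*)=0$ if the function is the second projection.

A product of varieties over $\bC^*$ is given the product of their functions. Then
\begin{equation}\label{eq:kun}
\Ch(X_1\times X_2)\simeq\Ch(X_1)\otimes_{\Lambda'}\Ch(X_2).
\end{equation}
The cover of $\bC^*\setminus1\subset\bC^*$ is $\bC\setminus\bZ$, so $h_*(\bC^*\setminus1)$ is $\Lambda'$ in degree $1$. Multiplication by $\bC^*\setminus1$ therefore raises degrees by one, for varieties as well as for simple morphisms.

\begin{proposition}\label{p:thom}
Let $B$ carry a function, and let $g:B\to\bC^c$ define $Y$. Then $\Ch(B\md{X/Y}\to B)$ is quasi-isomorphic to $\Ch(X\to Y)$ with degrees raised by $2c$. The same holds for ordinary chains. The quasi-isomorphisms can be chosen natural on any diagram of modifications, indexed by a finite poset, whose maps commute with $g$.
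\end{proposition}

\begin{proof}
Let $P=B\md{X/Y}$ and let $Z=X\times\bC^{rc}$ be the preimage of $Y$. Since $P\setminus Z\to B\setminus Y$ is an affine bundle, we may replace $P\to B$ by the map of pairs $(P,P\setminus Z)\to(B,B\setminus Y)$. Now excise to tubular neighbourhoods and apply the Thom isomorphism. For naturality, choose the neighbourhoods one after another, starting from the targets, so that they map into each other. Then use everywhere the cap product with the pull-back by $g$ of one cocycle generating $H^{2c}(\bC^c,\bC^c\setminus0)$.
\end{proof}

\begin{corollary}\label{c:hom}
A simple morphism $\phi:X\to Y$ is an isomorphism on integral homology. If it is over $\bC^*$, then $h_*(\phi)$ is the relative homology of $\widetilde X\to\widetilde Y$.
\end{corollary}

\begin{proof}
By \ref{p:thom}, $C(\phi)$ is acyclic exactly when $\phi$ is a homology isomorphism. So $S$ and $\Omega$ preserve and reflect acyclicity, and negligible varieties are acyclic. By the Milnor sequence, $t-1$ is then already bijective on the relative homology of the covers.
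\end{proof}

For a morphism $\phi:X\to Y$ of varieties with functions, put
\[ E(\phi)=(Y\times\bC)\md{X/Y\times0}=\{p(y,z)=u\xi\},\quad\text{with the function } f(y)-u. \]
Since $(Y\times\bC)^*\cong Y\times\bC^*$ has $h_*=0$, Proposition \ref{p:thom} shows that $\Ch(E(\phi))$ is $\Ch(\phi)$ with degrees raised by one. In particular
\begin{equation}\label{eq:E}
h_{i+1}(E(\phi))\cong h_i(\phi).
\end{equation}

The ring of $E(\phi)$ is $\mathcal O(Y\times\bC^m)[u,\,I_X/u]$, where $I_X$ is the ideal of $X$. So $E$ is functorial for maps of pairs $(Y\times\bC^m,X)$. Given a diagram of morphisms $\phi_\alpha:X_\alpha\to Y_\alpha$ indexed by a finite poset, choose presentations and add to the variables of $\phi_\alpha$ those of all $\phi_\beta$ to which it maps. The coordinate projections then make the $E(\phi_\alpha)$ into a commutative diagram, on which \eqref{eq:E} is natural at the level of chains.

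\begin{proposition}\label{p:cube}
\begin{enumerate}
\item If in such a diagram all varieties are over $\bC^*$, and $X_\alpha\to X_\beta$ and $Y_\alpha\to Y_\beta$ are simple, then $E(\phi_\alpha)^*\to E(\phi_\beta)^*$ is simple.
\item Consider a commutative cube of varieties over $\bC^*$, and let $\mathcal H$ be the homology of the total complex obtained by applying $\Ch$. Then $\mathcal H$ is a shift of $h_*(W)$ for some variety $W$ over $\bC^*$. If all edges in one direction are simple, $\mathcal H$ is also a shift of $h_*(\phi)$ for a simple morphism $\phi$ over $\bC^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
In $E(\phi)^*$ we have $\{u=0\}=X\times\bC^r$ and $\{u\ne0\}=Y\times\bC^m\times(\bC^*\setminus1)$, the last coordinate being $u/f(y)$. So (a) follows from \ref{p:glue} and \ref{t:simple}(d).

For (b), apply $E(\cdot)^*$ to all edges in one direction. This lowers the dimension of the cube by one and shifts $\mathcal H$. Continue until one vertex is left, keeping the simple direction for the last step. By (a), the edges in that direction stay simple.
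\end{proof}

\begin{theorem}\label{t:hyper}
Let $\phi:X'\to X$ be a simple morphism over $\bC^*$. Then there are a polynomial hyperplane and an integer $k$ such that $\pi_1(\bC^{n+1}\setminus V)=\bZ$, the general fibre $F$ is homotopy equivalent to the universal cover of $\bC^{n+1}\setminus V$, and $\widetilde H_{k+i}(F)\cong h_i(\phi)$ as $\Lambda$-modules for all $i\in\bZ$.
\end{theorem}

\begin{proof}
Call a variety with function $(Y,f)$ {\em good} if $Y$ is negligible, $0$ is a regular value, $V=f^{-1}(0)\approx\pt$, and $h_*(Y)$ is a shift of $h_*(\phi)$.

Embed $X$ in $\bC\times\bC^N$ so that its function is the first coordinate. Form $Y=C(\phi)$ with this embedding, and let $f$ be the first coordinate. As $X$ misses $0\times\bC^N$, the value $0$ is regular and $V$ is an affine bundle over $\bC^N$. By \ref{p:thom}, $(Y,f)$ is good. We describe two operations on good pairs.

{\em Suspension.} Write $Y=\{p(z)=0\}\subset\bC^m$ and extend $f$ to $\bC^m$. Put
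\[ Y_1=SY\times\bC=\{(u,z,\xi,v)\mid p(z)=u\xi\},\qquad f_1=f(z)+uv. \]
Up to a linear change of $v$, this is $E(f:Y\to\bC)$, so $h_*$ is shifted by two. For every regular value $c$ of $f$, the value $c$ is regular for $f_1$ and $f_1^{-1}(c)=S(f^{-1}(c))$. So $(Y_1,f_1)$ is good, with zero fibre $SV$.

{\em Looping.} Choose $y\in SY$ with $u(y)=1$. The line $y\times\bC\subset Y_1$ is the image of a section $s:\bC\to Y_1$ of $f_1$. Embed $Y_1$ in $\bC\times\bC^N$ with first coordinate $f_1$. Let $Y_2=C(s)$, and let $f_2$ be the first coordinate. Then $Y_2\approx\Omega Y$. By \ref{p:thom}, $h_*(Y_2)$ is a shift of $h_*(s)=h_*(Y_1)$. Since $0$ is a regular value of $f_1$ and of $f_1s$, the equations of $Y_1$ and the presentation of $s$ restrict over $0$ to equations of $SV$ and a presentation of $s(0)\to SV$. So $0$ is a regular value of $f_2$, with fibre $\Omega V\approx\pt$. Thus $(Y_2,f_2)$ is good.

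After finitely many loopings we have $Y\approx\pt$. After finitely many suspensions we then have $Y\sim\pt$ and $V\sim\pt$. Suspend twice more and multiply by a large affine space. Now $Y\cong\bC^{n+1}$ and $V\cong\bC^n$, so $f$ is a polynomial hyperplane.

Let $u,u'$ be the parameters of the last two suspensions. The locus $u=u'=0$ has codimension $2$ in $F$ and in $Y^*$. Its complement is an affine bundle over $\bC^2\setminus0$ in the first case, and over $(\bC^2\setminus0)\times\bC^*$ in the second, the last coordinate being $f$. So $F$ is simply connected, $\pi_1(Y^*)=\bZ$, and $\widetilde Y$ is the universal cover. By \ref{p:nec} and Whitehead's theorem, $F\to\widetilde Y$ is a homotopy equivalence. Finally, localization at $t-1$ kills $H_0(F)$ and leaves the other groups unchanged, so $\widetilde H_*(F)=h_*(Y)$.
\end{proof}

\section{Monodromy and higher homotopy groups}\label{s:main}

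\subsection{The general fibre}

We first construct simple morphisms which act on $h_*$ as multiplication by Alexander polynomials of torus knots. Fix $a\ge2$. For $d$ prime to $a$ put
\[ \nu_d=(t^{ad}-1)/(t^d-1). \]
If $d'$ divides $d$, then $\nu_{d'}$ divides $\nu_d$.

\begin{proposition}\label{p:basic}
Let $b$ be prime to $a$. There is a commutative diagram of varieties $X_d$ over $\bC^*$, for $d\mid b$, and of simple morphisms $X_d\to X_{d'}$, for $d'\mid d$, with the following property. Each $h_*(X_d)$ is concentrated in degree $5$, and the diagram of the $h_5(X_d)$ is isomorphic to that of the ideals $(\nu_d)\subset\Lambda'$ and their inclusions.
\end{proposition}

\begin{proof}
Replacing $b$ by a multiple, we may assume $b=al+1$.

{\em Step 1.} The quadric $Q=\{\alpha\beta=\gamma(\gamma-1)\}\subset\bC^3$ is an affine bundle over $\bP^1$, by $x=\gamma/\alpha=\beta/(\gamma-1)$. Let $L_d$ be the line with coordinate $\sigma$ and function $\sigma^d$, and let
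\[ R_d=\{x^a\neq\sigma^d\}\subset L_d\times Q . \]
This is the complement of a divisor, hence a variety. The maps $\sigma\mapsto\sigma^{d/d'}$ give morphisms $L_d\to L_{d'}$ and $R_d\to R_{d'}$. In $R_d$ we have $\{\alpha\neq0\}=U_d\times\bC^*$ and $\{\alpha=0\}=U_d\sqcup\bC^2$, where the plane lies over $x=\infty$. The maps $U_d\to U_{d'}$ are simple by \ref{p:cusp}. So $R_d\to R_{d'}$ is simple, by \ref{t:simple}(d), \ref{c:union} and \ref{p:glue}.

{\em Step 2.} Let $p(\sigma,z)$ present the submersion $R_1\to L_1$. Then $p(\sigma^d,z)$ presents $R_d\to L_d$. Put
\[ E_d=E(R_d\to L_d)=\{p(\sigma^d,z)=u\xi\},\qquad f=\sigma^d-u. \]
The map $E_d\to E_{d'}$ is simple, by Step 1 and \ref{p:glue} with $g=u$.

The map $(\sigma,u):E_d\to\bC^2$ is a submersion. So $0$ is a regular value of $f$, and $\sigma$ is a submersion on $f^{-1}(0)=\{p(\sigma^d,z)=\sigma^d\xi\}$. Over $\sigma\neq0$ this variety is $\bC^*\times\bC^m$. Over $\sigma=0$ it is an affine space, because $\{x\neq0\}\subset Q$ is a plane. By \ref{p:glue}, the map $\sigma:f^{-1}(0)\to\bC$ is simple, so $f^{-1}(0)$ is negligible. Applying \ref{p:glue} with $g=f$, we conclude that $E_d^*\to E_{d'}^*$ is simple.

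{\em Step 3.} The space $\widetilde L_d$ consists of $d$ copies of $\bC$. The fibres of the bundle $\widetilde R_d\to\widetilde L_d$ are homotopy equivalent to $\bP^1$ minus $a$ points. By \eqref{eq:E}, $h_*(E_d)$ is concentrated in degree $3$, where it is $H_1(\widetilde R_d)\otimes\Lambda'$.

The group $H_1(\widetilde R_d)$ is generated by the meridians of the $ad$ components of $\{x^a=\sigma^d=e^{2\pi i\tau}\}$. Since $a$ and $d$ are coprime, $t$ permutes these cyclically. The relations say that the $a$ meridians over one component of $\widetilde L_d$ add up to zero. So $h_3(E_d)=\Lambda'/(\nu_d)$, generated by the meridian at $x=\sigma=1$, $\tau=0$. The maps $E_d\to E_{d'}$ preserve these generators.

{\em Step 4.} Let $D_0=\{\sigma\neq0,1\}\subset L_b$ and $D=E(D_0\to L_b)$. The cover $\widetilde D_0$ is the complement of one free $\bZ$-orbit in $\widetilde L_b$. So $h_*(D)$ is $\Lambda'$ in degree $3$, generated by a small loop around $\sigma=1$, $\tau=0$.

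Map $D_0$ to $R_b$, over $L_b$, by $\alpha=\gamma=0$, $x=\sigma^l$. The function $x^a-\sigma^b$ pulls back to $\sigma^{al}(1-\sigma)$, so the loop goes to the meridian of Step 3. We obtain compatible maps $D\to E_d$ which induce the quotient maps $\Lambda'\to\Lambda'/(\nu_d)$. Put
\[ X_d=E(D^*\to E_d^*)^*. \]
By \eqref{eq:E}, $h_*(X_d)$ is the kernel $(\nu_d)$, placed in degree $5$. The maps $X_d\to X_{d'}$ are simple by Step 2 and \ref{p:cube}(a).
\end{proof}

\begin{proposition}\label{p:block}
For every mixed $m$ and every $j\geq1$ there is a simple morphism $\phi$ over $\bC^*$ such that $h_*(\phi)$ is $\Lambda/(\Phi_m^j)$, placed in a single degree.
\end{proposition}

\begin{proof}
Suppose first that $m$ is square-free, and write $m=ab$ with $a$ prime. Then $\nu_d=\prod_{e\mid d}\Phi_{ae}$. The powers $X_d^j$, for $d\mid b$, form a cube with simple edges. By \eqref{eq:kun} and \ref{p:cube}(b), it suffices to compute the homology of the complex of ideals
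\begin{equation}\label{eq:cx}
0\to(\nu_b^j)\to\bigoplus_{\ell}(\nu^j_{b/\ell})\to\bigoplus_{\ell<\ell'}(\nu^j_{b/\ell\ell'})\to\dots\to(\nu_1^j)\to0,
\end{equation}
where $\ell,\ell'$ run through the primes dividing $b$. The homology at the second term is
\[ \Big(\bigcap\nolimits_\ell(\nu^j_{b/\ell})\Big)\Big/(\nu_b^j)=(\nu_b^j/\Phi_m^j)/(\nu_b^j)\cong\Lambda/(\Phi_m^j). \]

To see that there is no other homology, localize at a maximal ideal $\mathfrak m$ of $\Lambda'$. Let $\Pi$ be the set of $e\mid b$ with $\Phi_{ae}\in\mathfrak m$. The ratio of two elements of $\Pi$ is a power of the residue characteristic. As $b$ is square-free, $\Pi$ has at most two elements, and if it has two their ratio is a prime.

If $b\notin\Pi$, some prime $\ell\mid b$ divides no element of $\Pi$. Then all inclusions $(\nu_d^j)\subset(\nu^j_{d/\ell})$ become equalities, and \eqref{eq:cx} becomes exact. If $b\in\Pi$, choose $\ell$ with $\Pi\subset\{b,b/\ell\}$. Then these inclusions become equalities except for $d=b$, and only the second term has homology.

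In general let $m_0$ be the product of the primes dividing $m$. Take the morphism just found for $m_0$, and replace the function $f$ by $f^{m/m_0}$. This replaces the relative homology of the covers by the module induced from $\bZ[t^{\pm m/m_0}]$. We conclude by \ref{c:hom} and the identity $\Phi_m(t)=\Phi_{m_0}(t^{m/m_0})$.
\end{proof}

\begin{theorem}\label{t:fibre}
Let each of $M_0,\dots,M_r$ be a finite direct sum of modules $\Lambda/(\Phi_m^j)$ with $m$ mixed. Then there are a polynomial hyperplane with simply connected general fibre $F$, and an integer $k$, such that $\widetilde H_{k+i}(F)\cong M_i$ for $0\le i\le r$ and all other reduced homology groups of $F$ vanish.

Consequently, a graded $\bQ[t,t^{-1}]$-module is a shift of $\widetilde H_*(F;\bQ)$ for some polynomial hyperplane if and only if it has finite dimension and all eigenvalues of $t$ are roots of unity of mixed order.
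\end{theorem}

\begin{proof}
For each cyclic summand take the morphism of \ref{p:block}. Multiply these morphisms by powers of $\bC^*\setminus1$, so that their homologies sit in the required relative degrees. Multiply their sources and targets by affine spaces, so that the dimensions agree. The disjoint union is simple by \ref{c:union}, and Theorem \ref{t:hyper} applies.

The second assertion follows from the first one, from the structure theorem for $\bQ[t,t^{-1}]$-modules, and from \ref{p:nec}.
\end{proof}

\begin{example}
Take $r=0$ and $M_0=\Lambda/((t^2-t+1)^j)$. We get a polynomial whose zero fibre is $\bC^n$ and whose general fibre is homotopy equivalent to a bouquet of $2j$ spheres. The monodromy has two Jordan blocks of size $j$, so it has infinite order for $j\ge2$. No homeomorphism of $\bC^{n+1}$ carries $V$ to a linear hyperplane, and this remains true after adding variables.
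\end{example}

\subsection{The first non-trivial homotopy group}

To reach all admissible modules, we first realize them by varieties over $\bC^*$ on which no further condition is imposed. Let us say that $M$ is {\em realizable} if there are a variety $W$ over $\bC^*$ and an integer $k$ with $h_k(W)\cong M$ and $h_i(W)=0$ for $i<k$. We can increase $k$ and $\dim W$ at will. So, by taking disjoint unions, finite direct sums of realizable modules are realizable.

We shall use three known facts.
\begin{enumerate}
\item[(i)] On a smooth affine complex variety, the singular, \'etale and \'etale \v Cech cohomology groups of a finite local system agree (\cite[XI.4.4]{SGA}, \cite[III.2.17]{Mil}).
\item[(ii)] For an abelian group $A$, the groups $Z^k(\Delta^q;A)$ of simplicial $k$-cocycles on the standard simplices form a simplicial $K(A,k)$ (\cite[\S23]{May}). For $k\geq2$ one has $H_{k+1}(K(A,k);\bZ)=0$, by the Hurewicz theorem.
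\item[(iii)] For a simplicial chain complex $Z_\bullet$, consider the diagram $I\mapsto Z_{|I|-1}$ of face maps, indexed by the non-empty subsets $I\subset\{0,\dots,N\}$. Its total complex computes the $N$-skeleton of $Z_\bullet$, and hence the total homology of $Z_\bullet$ in degrees $<N$ (\cite[Lemma 1.2.4.17]{Lu}). The comparison map is natural for maps commuting with faces.
\end{enumerate}

\begin{proposition}\label{p:real}
Every admissible module is realizable.
\end{proposition}

\begin{proof}
Let $A$ be a finite $\Lambda'$-module, $k\geq2$ and $N=k+2$. For non-empty $I\subset\{0,\dots,N\}$, let $\Delta^I$ be the simplex with vertex set $I$. The finite set $Z^k(\Delta^I;A)$, with its permutation $t$, determines a finite \'etale cover $K_I$ of $\bC^*$ such that $\widetilde K_I=Z^k(\Delta^I;A)\times\bC$. Put $K_\emptyset=\bC^*$, which has $h_*=0$. Restriction of cocycles makes $K_\bullet$ a cube over $\bC^*$. By (ii) and (iii), and with the grading used there, its total homology is $0$ below degree $k$, is $A$ in degree $k$, and is $0$ in degree $k+1$. By \ref{p:cube}(b), $A$ is realizable.

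Next let $L$ be realized by $W$ in degree $k\ge2$, and let $\rho:L\to A$ be a surjection. We claim that $\ker\rho$ is realizable. Regard $A$ as a local system on $W$. Since $t-1$ is invertible on $A$,
\[ H^k(W;A)=H^k\big(\Hom_{\Lambda'}(\Ch(W),A)\big)=\Hom_{\Lambda'}(L,A). \]
By (i), $\rho$ is represented by a \v Cech cocycle $c$ for some \'etale surjection $W_0\to W$ with $W_0$ affine. For $I\neq\emptyset$ let $W_I$ be the fibre product over $W$ of copies of $W_0$ indexed by $I$, and put $W_\emptyset=\bC^*$. These are varieties over $\bC^*$. Sending $(w_i)_{i\in I}$ to the cocycle
\[ (i_0<\dots<i_k)\mapsto c(w_{i_0},\dots,w_{i_k}) \]
defines a morphism of cubes $W_\bullet\to K_\bullet$.

The map $W_0\to W$ has local sections in the classical topology, so its \v Cech nerve computes $h_*(W)$. By (iii), so does the cube $W_\bullet$ in degrees $\le k+1$. The fundamental cocycle of $K(A,k)$ pulls back to $c$, so the induced map in degree $k$ is $\pm\rho$. View $W_\bullet\to K_\bullet$ as one cube. By the long exact sequence, its total homology vanishes in degrees $\le k$ and is $\ker\rho$ in degree $k+1$. The claim follows from \ref{p:cube}(b).

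Finally let $M$ be admissible. There is a finite direct sum $L$ of modules $\Lambda/(\Phi_m^j)$, with $m$ mixed, such that $L\otimes\bQ\cong M\otimes\bQ$. It is realizable, by \ref{p:block} and \eqref{eq:E}. Clearing denominators gives a map $M\to L$ with finite kernel and cokernel. Let $q>0$ kill the $\bZ$-torsion of $M$. Then $M$ embeds, with finite cokernel, in the realizable module $L\oplus M/qM$. By the claim, $M$ is realizable.
\end{proof}

\begin{theorem}\label{t:main}
For a non-zero $\Lambda$-module $M$ the following are equivalent:
\begin{enumerate}
\item $M$ is admissible;
\item there are a hypersurface $V\subset\bC^{n+1}$ isomorphic to $\bC^n$ and an integer $k\geq2$ such that $\pi_1(\bC^{n+1}\setminus V)=\bZ$, $\pi_i(\bC^{n+1}\setminus V)=0$ for $1<i<k$, and
\[ \pi_k(\bC^{n+1}\setminus V)\cong M\quad\text{as $\bZ[\pi_1]$-modules;} \]
\item $M\cong H_k(F)$ for some $k>0$, where $F$ is the general fibre of a polynomial hyperplane and $t$ acts as the monodromy around $0$.
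\end{enumerate}
\end{theorem}

\begin{proof}
The Hurewicz theorem and \ref{p:nec} give (b)$\Rightarrow$(c)$\Rightarrow$(a). Assume (a).

We first check that $M$ is killed by a product of polynomials $\Phi_m$ with $m$ mixed. For $M$ modulo its $\bZ$-torsion, take the characteristic polynomial. The torsion has a finite composition series. Each of its factors is a finite field, of some characteristic $\ell$, on which $t$ has an order $e>1$ prime to $\ell$. This factor is killed by $\Phi_{e\ell}$, since $\Phi_{e\ell}\equiv\Phi_e^{\ell-1}$ modulo $\ell$.

Write each $m$ in this product as $ab$, with $a,b>1$ coprime. Then $\Phi_m$ divides $\nu_b/\nu_1$. By \ref{p:basic}, the simple morphism $X_b\to X_1$ induces on $h_*$ the multiplication by $\nu_b/\nu_1$ on a free $\Lambda'$-module of rank one. Let $\psi$ be the product of these morphisms, one for each factor $\Phi_m$. By \eqref{eq:kun}, $\Ch(\psi)$ is equivalent to a shift of the complex
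\[ \Lambda'\xrightarrow{\ \Delta\ }\Lambda', \]
where $\Delta$ is a polynomial which kills $M$.

Let $W$ realize $M$, as in \ref{p:real}. The morphism $\phi=\psi\times\id_W$ is simple by \ref{t:simple}(d). By \eqref{eq:kun}, the lowest non-zero module $h_i(\phi)$ is $M/\Delta M=M$. Theorem \ref{t:hyper} now gives a polynomial hyperplane whose complement has fundamental group $\bZ$, and whose universal cover has $M$ as its first non-zero reduced homology group. The Hurewicz theorem yields (b).
\end{proof}

\begin{example}
Consider an isolated hypersurface singularity whose link is a homology sphere. The middle homology of its Milnor fibre is admissible, so it is the first non-trivial higher homotopy group of the complement of some $\bC^n\subset\bC^{n+1}$. The same holds for every non-zero finite abelian group of odd order, with $t=-1$, and for every non-zero ideal of $\bZ[\zeta_m]$, with $t=\zeta_m$ and $m$ mixed.
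\end{example}

\begin{note}
The integers $n$ and $k$ produced above are large, and we have not tried to minimize them. In particular the method says nothing about planes in $\bC^3$. Theorem \ref{t:main} prescribes only the first non-trivial module. Which full sequences of integral modules occur, beyond those of Theorem \ref{t:fibre}, is not determined here.
\end{note}

\end{document}
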